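\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theo}{Theorem}[subsection]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\A}{\mathcal{A}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\Der}{\mathfrak{D}}
\newcommand{\sym}{\mathfrak{s}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\Bt}{\widetilde{B}}
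\newcommand{\hot}{\mathbin{\widehat{\otimes}}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\im}{\operatorname{im}}

\title[On the $p$-adic closure of the crystalline locus]{On the $p$-adic closure of the locus of crystalline representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The crystalline lifts of a modulo $p$ representation of the Galois group of a $p$-adic field, taken in all Hodge--Tate weights together, are Zariski dense in its deformation space. We prove that their closure for the $p$-adic topology contains no analytic subspace of larger dimension than a single crystalline deformation space of regular weight. More precisely, on an affinoid subspace of larger dimension, all the crystalline points satisfy one non-trivial congruence which does not depend on their weights. There is no restriction on the prime, the field, the dimension or the residual representation.
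\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Let $K$ be an extension of $\Q_p$ of finite degree $d_K$, and let $\bar\rho:G_K\to\GL_n(\F)$ be a continuous representation over a finite field of characteristic $p$. The lifts of $\bar\rho$ are the points of an analytic space $\X$, the generic fiber of the framed deformation ring, which has dimension $n^2+d_Kn^2$ (\cite{BIP1}). By \cite{Kis08}, the crystalline lifts with given regular Hodge--Tate weights form a closed subspace of $\X$, which is empty or has dimension
$$
N=n^2+d_K\frac{n(n-1)}{2}.
$$
For $n=2$ and $K=\Q_p$, Rozensztajn has shown in \cite{Roz} that the unframed spaces with fixed determinant are finite unions of disks with holes. She bounds the number of disks and holes by a Breuil--M\'ezard multiplicity, which grows with the weight. The question we study here is what these spaces accumulate on when the weights are unbounded. It amounts to asking which representations are congruent to a crystalline one modulo every power of $p$.

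When the weights are bounded, a limit of crystalline representations is crystalline (\cite{Ber}, \cite{BC}, \cite{Kis08}). When they are not, two known results point in opposite directions. The Zariski closure of the crystalline points is all of $\X$ (\cite{Col}, \cite{Kis10}, \cite{Che}, \cite{Nak}, and \cite{BIP2} in general). On the other hand, the stack of all modulo $p$ representations has the same dimension as the special fiber of one crystalline stack of regular weight (\cite{EG}).

For the $p$-adic closure there is one obvious constraint: the Sen weights of a limit lie in $\Z_p$, so they are locally constant in any analytic family of limits. This accounts for $d_Kn$ conditions, and we know of no further bound in the published literature. We show that the correct number of conditions is $d_Kn(n+1)/2$.

\begin{thmx}[Corollary \ref{dimension}]
\label{A}
Let $Z$ be a locally closed analytic subspace of $\X$, all of whose points are $p$-adic limits of crystalline, or more generally of semi-stable, representations. Then $\dim Z\leq N$.
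\end{thmx}

The bound is attained for every $\bar\rho$, as $\bar\rho$ has a crystalline lift of regular weight by \cite{EG}. It can also be attained by families that contain no de Rham representation (Paragraph \ref{exdim2}).

Theorem \ref{A} comes from a statement about congruences. It says that on a family that is too large, the semi-stable points of all weights reduce into one hypersurface of the special fiber.

\begin{thmx}[Theorem \ref{congruence}]
\label{B}
Let $Z$ be a reduced and irreducible affinoid subspace of $\X$ with $\dim Z>N$. There exist a function $h$ on $Z$ of supremum norm $1$, a real number $\theta<1$ and an integer $m$, such that $|h(z)|<\theta$ for every point $z$ of $Z$ that is congruent modulo $p^m$ to a semi-stable representation.
\end{thmx}

Here the weights and the field of coefficients of the semi-stable representation are arbitrary.

A limit of semi-stable representations need not have any period, so we cannot use filtered modules. What survives in the limit is the restriction of Kisin's module with connection (\cite{Kis06}) to a fundamental annulus for Frobenius. This is a connection with $d_K$ simple poles, whose restrictions to the two ends of the annulus are identified by Frobenius. We call such an object a glued connection. The limit is no longer unipotent, but it is still solvable in the sense of Dwork, and solvability is enough to halve the number of parameters.

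\begin{thmx}[Theorem \ref{moduli}]
\label{C}
The Kodaira--Spencer map of a solvable glued connection of rank $n$ has rank at most $h^0+d_Kn(n-1)/2$, where $h^0$ is the dimension of its space of endomorphisms.
\end{thmx}

The proof shows that solvable deformations are isotropic for a variant of the form of Atiyah and Bott \cite{AB}. The idea of obtaining such a bound from isotropy is taken from Laumon's work on the global nilpotent cone \cite{Lau}, and the idea of comparing Kisin's connection with a Fuchsian one is present in \cite{LLHLM}. The main difficulty is that the exponents at the ends of the annulus can be Liouville numbers, in which case the Fuchs theorem of \cite{CM} does not apply. We replace it by an approximate normal form, in the spirit of almost reducibility (\cite{Eli}), and we compute in an asymptotic field as in \cite{LR}.

Our results fall short of a complete description of the closure. We do not prove that solvability characterizes its points, and our bound concerns its analytic subspaces only. We return to this in Paragraph \ref{questions}.

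\subsection*{Plan of the article}

Sections \ref{small}, \ref{reciprocity} and \ref{cohomology} prepare the proof of Theorem \ref{C}. In Section \ref{small} we compare two bases in which a connection is small. In Section \ref{reciprocity} we define glued connections and prove a reciprocity law for the solvable ones. In Section \ref{cohomology} we compute the Euler characteristic of the complex that controls their deformations.

Theorem \ref{C} is proved in Section \ref{mainsect}. We deduce Theorems \ref{A} and \ref{B} in Section \ref{application}, and Section \ref{examples} contains examples and open questions. The construction of the glued connection attached to a limit of semi-stable representations is postponed to Section \ref{construction}.

\subsection*{Notation}

The field of coefficients is $C=\mathbb{C}_p$, on which $G_K$ acts trivially. Analytic spaces are taken in the sense of Berkovich, and $\HH(x)$ is the completed residue field at a point $x$. The letter $L$ denotes a complete extension of $C$ with $|L^\times|=p^{\Q}$. A derivation of $L$ is always continuous and $C$-linear, and it acts on series in a variable $u$ through their coefficients.

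Let $K_0$ be the maximal unramified subfield of $K$, let $\pi$ be a uniformizer of $K$, and let $P\in K_0[u]$ be its minimal polynomial. We write $\varphi$ for the map which is the Frobenius on $K_0$, is linear over the coefficients, and sends $u$ to $u^p$.

The norm of a matrix is the largest norm of its entries. A basis $e$ is a row vector, and the matrix $A_e$ of a connection $\nabla$ is the matrix of $1$-forms with $\nabla e=eA_e$. If $e'=eG$, then
\begin{equation}
\label{gauge}
dG=GA_{e'}-A_eG.
\end{equation}

\section{Small bases of solvable differential modules}
\label{small}

\subsection{Solvable modules}

Let $a\in C$, $\rho>0$ and $t=u-a$. Let $\eta=\eta_{a,\rho}$ be the point of the affine line over $L$ given by the Gauss norm of center $a$ and radius $\rho$. We norm the $1$-forms at $\eta$ by $|dt/t|=1$. We say that $\eta$ is irrational if $\rho\notin p^\Q$. In this case $\HH(\eta)$ is a field of Laurent series in $t$, and we write $\res_\eta\alpha$ for the coefficient of $dt/t$ in a form $\alpha$.

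Let $M$ be a vector space of dimension $n$ over $\HH(\eta)$ with a connection, and let $\nabla_t$ be the action of $t\,d/dt$.

\begin{defi}
We say that $M$ is solvable if $\limsup_s\|\binom{\nabla_t}{s}v\|^{1/s}\leq1$ for all $v\in M$. We say that a basis $e$ is $\eps$-small if $|A_e|\leq\eps$.
\end{defi}

Solvability can be checked on a set of generators. It means that the horizontal sections converge on the generic open disk of radius $\rho$.

\begin{lemm}
\label{DR}
There is a constant $c$, depending only on $n$ and $p$, with the following property. If $M$ is solvable, $v\in M$ and $s\geq1$, then $\binom{\nabla_t}{s}v$ and $\nabla_t^sv$ are linear combinations of $v,\nabla_tv,\dots,\nabla_t^{n-1}v$, with coefficients of norm at most $cs^{n-1}$ and $c$ respectively.
\end{lemm}

\begin{proof}
The first bound is the theorem of Dwork and Robba (\cite{DR}, \cite[Chapter 18]{Ked10}), applied to the submodule generated by $v$. The second follows, as $\nabla_t^s$ is a $\Z$-linear combination of the $j!\binom{\nabla_t}{j}$ and $|j!|j^{n-1}$ is bounded.
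\end{proof}

\begin{lemm}
\label{smallexists}
A solvable module has an $\eps$-small basis for every $\eps>0$.
\end{lemm}

\begin{proof}
By the Frobenius antecedent theorem (\cite[Theorem 10.4.2]{Ked10}), for every $k$ the module $M$ is the pullback of a solvable module $M_k$ by $t\mapsto t^{p^k}$. By Lemma \ref{DR}, a cyclic vector gives a $c$-small basis of $M_k$. Its pullback is $c|p|^k$-small.
\end{proof}

\subsection{The form attached to two bases}
\label{twobases}

Let $M$ be a free module with connection over a ring of analytic functions in $u$, and let $\delta$ be a derivation of $L$. A basis $e$ gives a lift $\delta^e$ of $\delta$ to $M$, namely the one that kills $e$. We set $\xi^e=[\delta^e,\nabla]$. This is a $1$-form with values in $\End M$, and its matrix in the basis $e$ is $\delta A_e$. If $e'=eG$, then $b=\delta^{e'}-\delta^e$ is the endomorphism with matrix $-(\delta G)G^{-1}$ in the basis $e$, and
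\begin{equation}
\label{changexi}
\xi^{e'}=\xi^e-\nabla b.
\end{equation}

Fix two derivations $\delta_1,\delta_2$, and denote by $\xi_i^e$ and $b_i$ the corresponding objects. We define a scalar $1$-form by
$$
\omega(e,e')=\tr\big(b_1(\xi_2^e+\xi_2^{e'})-b_2(\xi_1^e+\xi_1^{e'})\big).
$$
Let $e''$ be a third basis and $b'_i=\delta_i^{e''}-\delta_i^{e'}$. Expanding with (\ref{changexi}) gives
\begin{equation}
\label{cocycle}
\omega(e,e')+\omega(e',e'')-\omega(e,e'')=d\tr(b_1b'_2-b_2b'_1).
\end{equation}

Now let $F$ be the completed residue field at a non-rigid point of the line over $L$, and fix a positive value for $|du|$. Suppose that $\delta_1$ and $\delta_2$ act on $F$ with norm at most $2$. Suppose also that we have a linear map $\res:F\,du\to L$ that kills exact forms and satisfies $|\res\alpha|\leq|\alpha|$. The point of the next result is that no bound on the change of basis is needed.

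\begin{prop}
\label{pivot}
If $e$ and $e'$ are $\eps$-small bases of a module with connection over $F$, then $|\res\omega(e,e')|\leq4\eps$.
\end{prop}

\begin{proof}
Write $e'=eG$, and apply Gaussian elimination to $G$, always taking a pivot of largest norm. After permuting both bases we get $G=U^-\Delta U^+$, where $U^-$ and $U^+$ are lower and upper unipotent with integral entries, and $\Delta$ is diagonal with $|\Delta_1|\geq\dots\geq|\Delta_n|$. So the leading principal minor $m_k$ has the largest norm among the minors of $G$ of size $k$.

By (\ref{gauge}), every minor $m$ of size $k$ satisfies $|dm|\leq\eps|m_k|$. The entries of $U^\pm$ are of the form $m/m_k$, so $|dU^\pm|\leq\eps$. Hence the bases $f=eU^-$ and $f'=e'(U^+)^{-1}$ are $\eps$-small, and $f'=f\Delta$.

By (\ref{cocycle}) it is enough to bound $\omega$ on the pairs $(e,f)$, $(f,f')$ and $(f',e')$. For the first and the last pair, the change of basis and its inverse are integral. So the $b_i$ have norm at most $2$ and the $\xi_i$ have norm at most $2\eps$, in either basis. For the pair $(f,f')$, the $b_i$ are diagonal with entries of norm at most $2$. Only the diagonal entries of $\xi_i^f$ and $\xi_i^{f'}$ then contribute to the trace. They are the same in the two bases, so they have norm at most $2\eps$.
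\end{proof}

The lift $\delta^e$ does not change if $e$ is multiplied by an element of $\GL_n(C(u))$. We say that a basis is \emph{$\eps$-small up to constants} if it becomes $\eps$-small after such a multiplication. Proposition \ref{pivot} applies to these bases as well.

\subsection{Exponents}

\begin{lemm}
\label{exponents}
Let $\eta=\eta_{a,\rho}$ be irrational, and let $\eps<1\leq R$ be elements of $p^\Q$. Let $e$ be a basis of a module with connection $M$ over $\HH(\eta)$. Suppose that $A_e=(J+B)\,dt/t$ with $J\in M_n(L)$, $|J|\leq R$ and $|B|\leq\eps^nR^{1-n}$.
\begin{enumerate}
\item If $M$ is solvable, each eigenvalue of $J$ is at distance at most $\eps$ from an integer.
\item If $J$ is upper triangular with entries in $\Z_p$, then $e$ is $2\eps$-small up to constants.
\end{enumerate}
\end{lemm}

\begin{proof}
In case (1) we can replace $L$ by a finite extension and conjugate by an element of $\GL_n(\OO_L)$, so that $J$ is upper triangular in both cases. Let $\nu_1,\dots,\nu_n$ be its diagonal entries. We multiply $e$ by $\diag(1,c,\dots,c^{n-1})$, where $c\in C$ and $|c|=\eps/R$. Then $A_e$ is at distance at most $\eps$ from $\diag(\nu_i)\,dt/t$.

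For (2), choose integers $k_i$ with $|\nu_i-k_i|\leq\eps$ and $c_i\in C$ with $1\leq|c_it^{-k_i}|\leq2$, and multiply $e$ by $\diag(c_it^{-k_i})$.

For (1), let $eG$ be an $\eps$-small basis, and permute both bases as in the proof of Proposition \ref{pivot}. By (\ref{gauge}), the form $dm_k/m_k+(\nu_1+\dots+\nu_k)\,dt/t$ has norm at most $\eps$. The residue of $dm_k/m_k$ is an integer, so each sum $\nu_1+\dots+\nu_k$ is at distance at most $\eps$ from an integer.
\end{proof}

\section{Glued connections and a reciprocity law}
\label{reciprocity}

\subsection{Definitions}

We fix real numbers $|\pi|^p<r_-<r<r_+<|\pi|$, with $r_-$, $r$ and $r_+$ not in $p^\Q$. We work on the $u$-line over $L\otimes_{\Q_p}K_0$. It consists of $[K_0:\Q_p]$ copies of the line over $L$, which are permuted by $\varphi$. An annulus or a circle means the union of the corresponding subsets of all the copies.

Let $Y$, $Y_0$ and $Y_1$ be the annuli where $|u|$ lies in $[r_-,r_+^{1/p}]$, in $[r_-,r_+]$ and in $[r_-^{1/p},r_+^{1/p}]$ respectively. Let $S\subset Y$ be the set of zeros of $P$. It consists of $d_K$ points defined over $C$.

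The skeleton $\T$ is the set of points $\eta_{a,\rho}$ of $Y$, where $\rho>0$ and $a$ is $0$ or a point of $S$. For $y\in Y\setminus S$ we define $|du|_y$ as the minimum of the $|u-a|_y$, for these $a$ in the copy that contains $y$. This is continuous in $y$, and agrees on $\T$ with our previous normalization.

\begin{defi}
A glued connection of rank $n$ over $L$ is a free $\OO(Y)$-module $M$ of rank $n$, with a connection that has at most simple poles along $S$, and a horizontal isomorphism $\varphi^*(M|_{Y_0})\simeq M|_{Y_1}$. It is solvable if $M\otimes\HH(\eta)$ is solvable for all $\eta\in\T$.
\end{defi}

Until the end of Section \ref{mainsect} we fix a solvable glued connection $M$ and a basis $e$ of $M$. Let $\A$ be the ring of functions on the annulus $r\leq|u|\leq r^{1/p}$, and let $F_0$ and $F_1$ be the rings of functions on its inner and outer circles. We write $M_\A$, $M_0$ and $M_1$ for the restrictions of $M$, and $\varphi:M_0\to M_1$ for the gluing map. We write $\res_0$ and $\res_1$ for the residues on the two circles, summed over all copies.

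For $a\in S$, let $\Theta_a$ be the residue of the connection at $a$. Lemma \ref{exponents}, applied at $\eta_{a,\rho}$ with $\rho\to0$, shows that the eigenvalues of $\Theta_a$ are in $\Z_p$. So we can fix a basis $e_a\in e\GL_n(L)$ in which $\Theta_a$ is upper triangular with entries in $\Z_p$.

\subsection{Residues outside the skeleton}
\label{outside}

Let $\mathcal{D}$ be a connected component of $Y\setminus(\T\cup S)$. It is attached to $\T$ at a point $\eta_{a,\rho}$ with $\rho\in p^\Q$. Take $c\in C$ with $|c|=\rho$ and set $v=(u-a)/c$, so that $|dv|=1$ on $\mathcal{D}$. Then $\mathcal{D}$ is the locus $|Q(v)|<1$, for a monic $Q\in\OO_L[v]$ with irreducible reduction.

Let $1/2<\sigma<1$ with $\sigma\notin p^\Q$. The locus $|Q|=\sigma$ is a single point $y_\sigma$, which tends to $\eta_{a,\rho}$ when $\sigma\to1$. The elements of $\HH(y_\sigma)$ are the convergent series $h=\sum_{i\in\Z}h_iQ^i$ with $h_i\in L[v]$ and $\deg h_i<\deg Q$. The norm is $\max_i|h_i|\sigma^i$, where $|h_i|$ is the Gauss norm. So a derivation of $L$ of norm at most $1$ acts on $\HH(y_\sigma)$ with norm at most $1/\sigma<2$, and it preserves $\OO(\mathcal{D})$.

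We define $\res_{y_\sigma}(h\,dv)$ as the coefficient of $v^{\deg Q-1}$ in $h_{-1}$. For a rational form, this is the sum of the residues at the poles where $|Q|<\sigma$. It satisfies the hypotheses of Paragraph \ref{twobases}. By density of rational forms, the residue theorem holds on any affinoid whose boundary consists of such points and of irrational points of $\T$.

Finally, $M$ has a horizontal basis on $\mathcal{D}$. Indeed, over a finite Galois extension of $L$ the set $\mathcal{D}$ becomes a union of open disks of radius $\rho$. On each of them $M$ is trivial by Dwork's transfer theorem (\cite[Theorem 9.6.1]{Ked10}), and horizontal sections satisfy Galois descent.

\subsection{The reciprocity law}

\begin{prop}
\label{law}
Let $\delta_1,\delta_2$ be derivations of $L$ of norm at most $1$. Let $f_0$ and $f_1$ be bases of $M_0$ and $M_1$ that are $\eps$-small up to constants. Then
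$$
\Big|\res_1\omega(e,f_1)-\res_0\omega(e,f_0)-\sum_{a\in S}\res_a\omega(e,e_a)\Big|\leq4\eps.
$$
\end{prop}

\begin{proof}
By Lemma \ref{exponents}, for each $a\in S$ there is an irrational point $\eta_a=\eta_{a,\rho}$, with $\rho$ very small, at which $e_a$ is $\eps$-small up to constants. We have $\res_{\eta_a}\omega(e,e_a)=\res_a\omega(e,e_a)$. Let $\T'$ be the compact part of $\T$ bounded by the $\eta_a$ and by the two circles.

By Lemma \ref{smallexists} and the density of $L(u)$, at each point of $\T'$ there is a basis in $e\GL_n(L(u))$ whose connection matrix has norm less than $\eps$. This remains true in a neighborhood. So we can cut $\T'$ at finitely many irrational points into trees $\T_j$, and find bases $e^{(j)}=eG_j$ with $G_j\in\GL_n(L(u))$ and $|A_{e^{(j)}}|<\eps$ on $\T_j$.

The poles of $G_j^{\pm1}$ that retract to $\T_j$ lie in finitely many components $\mathcal{D}$. In each of them choose $\sigma$ so close to $1$ that the poles satisfy $|Q|<\sigma$ and that $e^{(j)}$ is $\eps$-small at $y_\sigma$. Let $g$ be a horizontal basis on $\mathcal{D}$. The form $\omega(e,g)$ is holomorphic on $\mathcal{D}$, so by (\ref{cocycle}) and Proposition \ref{pivot},
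$$
|\res_{y_\sigma}\omega(e,e^{(j)})|=|\res_{y_\sigma}\omega(g,e^{(j)})|\leq4\eps.
$$
By the residue theorem, the residue of $\omega(e,e^{(j)})$ at the outer end of $\T_j$ differs by at most $4\eps$ from the sum of its residues at the other ends.

We now sum over $j$. At a cut point the two adjacent trees contribute with opposite signs, and their contributions cancel up to $4\eps$, again by (\ref{cocycle}) and Proposition \ref{pivot}. For the same reason, at an end of $\T'$ we can replace $e^{(j)}$ by $f_0$, $f_1$ or $e_a$. The result follows from the ultrametric inequality.
\end{proof}

\section{Cohomology of a glued connection}
\label{cohomology}

\subsection{The deformation complex}

Let $W$, $W_0$ and $W_1$ be the modules of endomorphisms of $M_\A$, $M_0$ and $M_1$. We denote restriction to the two circles by $|_0$ and $|_1$. The map $\varphi$ acts on forms by pullback, so that $\varphi(du/u)=p\,du/u$ and $\res_1\varphi(\alpha)=p\res_0\alpha$. We define a complex of Banach spaces by
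$$
\CC^0=W,\qquad \CC^1=W\tfrac{du}{P}\oplus W_1,\qquad \CC^2=W_1\,du,
$$
$$
\partial^0x=\big(\nabla x,\ x|_1-\varphi(x|_0)\big),\qquad
\partial^1(\alpha,y)=\alpha|_1-\varphi(\alpha|_0)-\nabla y.
$$
Let $H^i$ be its cohomology and $h^i=\dim_LH^i$.

\begin{lemm}
\label{complement}
We have $W_1=\varphi(W_0)\oplus W_1'$ with $W_1'=\bigoplus_{0<i<p}u^i\varphi(W_0)$. The operator $\nabla_u$ preserves both summands and has a bounded inverse on $W_1'$.
\end{lemm}

\begin{proof}
Let $f$ be a basis of $M_0$ with $A_f=A\,du/u$ and $|A|<1$. In the basis $\varphi(f)$ we have $\nabla_u=u\,d/du+p\ad\varphi(A)$. On $W_1'$ the first term is a bijective isometry, and the second has norm less than $1$.
\end{proof}

\subsection{The Euler characteristic}

We refer to \cite{Ser} for compact operators. We call an operator Fredholm if it is invertible modulo compact operators. Its index is the dimension of its kernel minus that of its cokernel.

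\begin{prop}
\label{euler}
The maps $\partial^0$ and $\partial^1$ have closed image, the $h^i$ are finite, and $h^1=d_Kn^2+h^0+h^2$.
\end{prop}

\begin{proof}
We compare $\CC$ with an acyclic complex. We use the bases $f$ and $\varphi(f)$ of the previous proof, and we trivialize forms by $du/u$. Let $\Pi^-$ and $\Pi^+$ be the projections of $W_i$ on its subspaces $W_i^-$ and $W_i^+$ of series in degrees $<0$ and $\geq0$. They commute with $u\,d/du$ and with $\varphi$. They commute with multiplications modulo compact operators, since for a Laurent polynomial the commutator has finite rank. So $\nabla'=\Pi^-\nabla_u\Pi^-+\Pi^+\nabla_u\Pi^+$ differs from $\nabla_u$ by a compact operator, and $\nabla'\varphi=p\varphi\nabla'$.

Let $E=W_0^-\oplus W_1^+$, and let $\CC'$ be the complex $E\to E\oplus W_1\to W_1$ with differentials
$$
(x,x')\mapsto\big((\nabla'x,\nabla'x'),\ x'-\varphi x\big),\qquad
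\big((x,x'),y\big)\mapsto x'-p\varphi x-\nabla'y.
$$
The two maps $E\to W_1$ that appear here are injective, and both have cokernel $W_1'\cap W_1^-$. On this space $\nabla'$ is invertible, by the proof of Lemma \ref{complement}. So $\CC'$ is acyclic.

Let $\iota:W\to E$ be the map $x\mapsto(\Pi^-x|_0,\Pi^+x|_1)$. If the projections were defined with the basis $e$, then $\iota$ would be an isomorphism, and the maps $x\mapsto\Pi^+x|_0$ and $x\mapsto\Pi^-x|_1$ would be compact. The projections commute with a change of basis modulo compact operators. So these two maps are compact, and $\iota$ is Fredholm. The same formula defines a Fredholm map $W\,du/P\to E$. As $W\,du/u$ has codimension $d_Kn^2$ in $W\,du/P$, its index exceeds that of $\iota$ by $d_Kn^2$. Taking the identity on $W_1$, we get Fredholm maps $\CC^i\to\CC'^i$ that commute with the differentials modulo compact operators.

We transport a section of the last differential of $\CC'$, and obtain a bounded map $s:\CC^2\to\CC^1$. Then $\partial^1s-1$ is compact, and $(\partial^0,s):\CC^0\oplus\CC^2\to\CC^1$ is Fredholm of index $-d_Kn^2$. The first property shows that $\im\partial^1$ is closed of finite codimension, and that $\partial^1s:\CC^2\to\im\partial^1$ has index $h^2$. By the snake lemma, $\partial^0:\CC^0\to\ker\partial^1$ has finite-dimensional kernel and cokernel, hence closed image, and its index $h^0-h^1$ is $-d_Kn^2-h^2$.
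\end{proof}

The spaces $\CC^i$ are of countable type, so their closed subspaces have closed complements (\cite[\S10]{Sch}). Hence $\CC$ is the direct sum of its cohomology and of a contractible complex.

\subsection{The Kodaira--Spencer map}
\label{KS}

Let $\Der$ be a finite-dimensional $L$-vector space of derivations of $L$. For $\delta\in\Der$, the pair $(\xi^e,\delta^{\varphi(e)}-\delta^e)$ is a cocycle by (\ref{changexi}). We denote its class by $\kappa(\delta)\in H^1$.

We call \emph{symmetry} of $M$ an operator $\delta^e+x$ on $M_\A$, with $\delta\in\Der$ and $x\in W$, which commutes with $\nabla$ and with $\varphi:M_0\to M_1$. These two conditions say exactly that $\partial^0x$ is the cocycle above. So the space $\sym$ of symmetries sits in an exact sequence
\begin{equation}
\label{symseq}
0\to H^0\to\sym\to\Der\xrightarrow{\ \kappa\ }H^1.
\end{equation}

\section{The number of moduli of a solvable glued connection}
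\label{mainsect}

\subsection{Statement}

For $a\in S$, let $z_a\geq n$ be the dimension of the centralizer of $\Theta_a$.

\begin{theo}
\label{moduli}
The rank of $\kappa$ is at most $h^0+\frac12\sum_{a\in S}(n^2-z_a)$. In particular,
$$
\dim\Der\leq\dim\sym+d_K\frac{n(n-1)}2.
$$
\end{theo}

The second assertion follows from the first by (\ref{symseq}).

\begin{rema}
The complex $\CC$ is not self-dual, because $\varphi$ multiplies residues by $p$. So there is no natural symplectic form on $H^1$. We will instead use primitives of the forms $\xi^e$ on the two circles to build many linear forms that vanish on the image of $\kappa$. These primitives may exist only approximately, and this is the reason for the next paragraph.
\end{rema}

\subsection{An asymptotic field}

Fix a non-principal ultrafilter on the positive integers. All statements about an index $k$ are meant for almost all $k$ in the sense of this ultrafilter. A sequence $(x_k)$ in a Banach space $X$ over $L$ is \emph{moderate} if $\|x_k\|\leq p^{ck}$ for some constant $c$. It is \emph{negligible} if, for each constant $c$, we have $\|x_k\|\leq p^{-ck}$.

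We write $\mathbf{X}$ for the space of moderate sequences modulo negligible ones. Then $\bL$ is a field containing $L$, and $\mathbf{X}$ is an $\bL$-vector space, equal to $X\otimes_L\bL$ if $X$ has finite dimension. The construction is functorial, so we get a complex $\mathbf{C}$ from $\CC$. By the splitting that follows Proposition \ref{euler}, its cohomology is $H^i\otimes_L\bL$. A moderate sequence of bounded linear forms on $X$ gives a linear form on $\mathbf{X}$, which is zero if and only if the sequence is negligible.

We say that an element of $\bW$, $\bW_0$ or $\bW_1$, or a matrix, is \emph{short} if it has a representative whose entries (in the basis $e$) are Laurent polynomials with degrees in $[-ck^2,ck^2]$, for some constant $c$. Short elements are stable under sums, products and derivations of $L$. Suppose that a sequence on a circle is moderate on a fixed annulus that contains this circle in its interior. Then it is short, as its terms of degree $j$ with $|j|>k^2$ form a negligible sequence. This applies to the matrix $\Phi$ defined by $\varphi(e)=e\Phi$, and to its inverse. So an element $x$ of $\bW_0$ is short if and only if $\varphi(x)$ is short.

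\subsection{An approximate normal form}

\begin{prop}
\label{normalform}
There is a sequence of bases $f_k=eG_k$ of $M_0$, with $(G_k)$ and $(G_k^{-1})$ moderate and short, such that $A_{f_k}=(J_k+B_k)\,du/u$, where $(B_k)$ is negligible and, on each copy of the circle, $J_k$ is an upper triangular matrix with entries in $\Z$.
\end{prop}

\begin{proof}
We work on one copy. As $M$ is solvable on $Y_0$, a root of unity $\zeta$ of $p$-power order acts on $M|_{Y_0}$ by $\sum_s(\zeta-1)^s\binom{\nabla_u}{s}$. This action is horizontal, and semi-linear over $u\mapsto\zeta u$.

We use Dwork's construction of exponents (\cite[\S13.5]{Ked10}, \cite[\S3.4]{Ked15}), which needs no Diophantine hypothesis. Fix a closed annulus in the interior of $Y_0$ that has the circle $|u|=r$ in its own interior. The construction gives, for all large $k$, a basis $eG_k$ on this annulus made of eigenvectors for $\mu_{p^k}$, with $|G_k^{\pm1}|\leq p^{ck}$ for a constant $c$.

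Let $\zeta\mapsto\zeta^{a_i}$ be the character of the $i$-th vector. Let $n_{ij}$ be an integer congruent to $a_j-a_i$ modulo $p^k$, of smallest absolute value. The matrix of $\nabla_u$ in this basis is moderate on the annulus, and its entry $(i,j)$ only has terms of degree congruent to $n_{ij}$ modulo $p^k$. So on the circle this entry equals its term of degree $n_{ij}$ up to a negligible error, and it is negligible unless $n_{ij}=O(k)$.

The condition $n_{ij}=O(k)$ is an equivalence relation on the indices, and $n_{ij}+n_{jl}=n_{il}$ within a class. Choose an index $o$ in each class, and multiply the $i$-th vector of this class by $u^{-n_{oi}}$. The matrices $G_k^{\pm1}$ are still moderate and short. The matrix of $\nabla_u$ is now constant up to a negligible error, so it defines an element $J$ of $M_n(\bL)$.

By Lemma \ref{exponents}, the characteristic polynomial of $J$ splits over $\bL$, and its roots are represented by sequences of integers. It remains to put $J$ in Jordan form by an element of $\GL_n(\bL)$.
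\end{proof}

\begin{coro}
\label{horizontal}
Let $Z_i$ be the space of short horizontal elements of $\bW_i$. Then $Z_0$ has finite dimension over $\bL$, and $\varphi:Z_0\to Z_1$ is an isomorphism.
\end{coro}

\begin{proof}
The second assertion follows from Lemma \ref{complement}. For the first we work on one copy, in the basis $f_k$. Up to a negligible error, $\nabla_u$ acts on the coefficient of $u^j$ by the integral matrix $j+\ad J_k$. Given an integer $\nu$, at most one integer $j$ in $[-k^3,k^3]$ has $|j+\nu|<1/(2k^3)$. So outside a set of at most $n^2$ values of $j$ in this range, $j+\ad J_k$ has an inverse of norm at most $(2k^3)^{n^2}$.

Hence all elements of $Z_0$ have representatives in one sequence of subspaces of dimension at most $n^4$. Any $n^4+1$ of them satisfy, for each $k$, a linear relation whose largest coefficient has norm $1$. So they are linearly dependent over $\bL$.
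\end{proof}

\subsection{Proof of Theorem \ref{moduli}}

Let $\ell$ be the rank of $\kappa$, and let $z=\dim Z_0=\dim Z_1$. Choose $\delta_1,\dots,\delta_\ell\in\Der$ of norm at most $1$ whose images by $\kappa$ are linearly independent, and let $(\xi_i,y_i)$ be the corresponding cocycles. The $y_i$ are short, as their matrices are $-(\delta_i\Phi)\Phi^{-1}$. We write $W(a)$ for the fiber of $W$ at $a$.

\medskip
\noindent{\bf Step 1:} We construct linear forms on $H^1\otimes\bL$.

Let $\mathcal{Q}$ be the space of pairs $(\lambda,b)$ of the following kind. Here $\lambda\in\bL^\ell$, and $b$ consists of short elements $b_0\in\bW_0$ and $b_1\in\bW_1$ and of elements $b_a\in W(a)\otimes\bL$ for $a\in S$. With $\xi_\lambda=\sum\lambda_i\xi_i$, we require that
$$
\nabla b_0=\xi_\lambda|_0,\qquad\nabla b_1=\xi_\lambda|_1,\qquad[\Theta_a,b_a]=\res_a\xi_\lambda.
$$
When $\lambda$ is the $i$-th standard basis vector, a solution $b^i$ is given by
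$$
b^i_0=\delta_i^{f_k}-\delta_i^e,\qquad b^i_1=\delta_i^{\varphi(f_k)}-\delta_i^e,\qquad b^i_a=(\delta_i^{e_a}-\delta_i^e)(a).
$$
This follows from (\ref{changexi}): as $\delta_i$ kills $\Z_p$, the forms $\xi_i^{f_k}$ and $\xi_i^{\varphi(f_k)}$ are negligible, and $\xi_i^{e_a}$ has no pole at $a$. So
\begin{equation}
\label{dimQ}
\dim\mathcal{Q}=\ell+2z+\sum_az_a.
\end{equation}

To any family $b$ we attach the linear form on $\mathbf{C}^1$ given by
$$
\Lambda_b(\alpha,y)=\res_1\tr(b_1\alpha)-\res_0\tr(b_0\alpha)-\sum_a\tr(b_a\res_a\alpha).
$$
It does not depend on $y$, and we also write it $\Lambda_b(\alpha)$. If $(\lambda,b)\in\mathcal{Q}$ and $x\in\bW$, integration by parts and the residue theorem give
$$
\Lambda_b(\nabla x)=-\res_1\tr(x\xi_\lambda)+\res_0\tr(x\xi_\lambda)+\sum_a\res_a\tr(x\xi_\lambda)=0.
$$
So we get a linear map $\Lambda$ from $\mathcal{Q}$ to the dual of $H^1\otimes\bL$.

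\medskip
\noindent{\bf Step 2:} These forms vanish on the image of $\kappa$.

Suppose first that $\lambda=0$. Then $\Lambda_b(\xi_j)=0$, as we see by writing $\xi_j$ in terms of its primitives $b^j$ and integrating by parts. It remains to compute $\Lambda_{b^i}(\xi_j)$.

Let $\omega$ be the form attached to $\delta_i$ and $\delta_j$. In $\bL$ we have
$$
\res_0\omega(e,f_k)=\res_0\tr(b_0^i\nabla b_0^j-b_0^j\nabla b_0^i)=2\res_0\tr(b_0^i\xi_j).
$$
In the same way, $\res_1\omega(e,\varphi(f_k))=2\res_1\tr(b^i_1\xi_j)$ and $\res_a\omega(e,e_a)=2\tr(b^i_a\res_a\xi_j)$. By Lemma \ref{exponents}, the bases $f_k$ and $\varphi(f_k)$ are $\eps_k$-small up to constants, for a negligible sequence $(\eps_k)$. So Proposition \ref{law} gives $2\Lambda_{b^i}(\xi_j)=0$. Hence
\begin{equation}
\label{upper}
\dim\im\Lambda\leq h^1-\ell.
\end{equation}

\medskip
\noindent{\bf Step 3:} We describe the kernel of $\Lambda$.

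Let $\mathcal{K}$ be the space of triples $(\lambda,b,\mu)$, where $(\lambda,b)\in\mathcal{Q}$ and $\mu$ is a linear form on $\mathbf{C}^2$ with $\Lambda_b=\mu\circ\partial^1$. Then $\dim\mathcal{K}=\dim\ker\Lambda+h^2$. As $\CC$ is split, each such $\mu$ comes from a moderate sequence of bounded linear forms. The condition on $\mu$ says that
\begin{equation}
\label{mu}
\mu\circ\nabla=0\quad\text{on }\bW_1,\qquad\Lambda_b(\alpha)=\mu(\alpha|_1)-\mu(\varphi(\alpha|_0))\quad\text{for all }\alpha.
\end{equation}

We claim that for $c$ large enough, $\mu$ kills every moderate $\beta$ whose terms, in the basis $e$, all have degree $>ck^2$ or all have degree $<-ck^2$. In the first case, $\beta$ extends to a moderate holomorphic form $\alpha$ on the annulus, and $\alpha|_0$ is negligible. As $b_1$ is short we have $\Lambda_b(\alpha)=0$, so $\mu(\beta)=0$.

In the second case, use Lemma \ref{complement} to write $\beta=\varphi(\beta')+\nabla y$ with $y\in\bW_1'$. As $\Phi^{\pm1}$ are short, $\beta'$ has a representative whose terms have degree $<-c'k^2$, where $c'$ tends to infinity with $c$. So $\beta'$ extends to a moderate holomorphic form $\alpha$ on the annulus, and $\alpha|_1$ is negligible. As $b_0$ is short we have $\Lambda_b(\alpha)=0$, so $\mu(\beta)=\mu(\varphi(\beta'))=0$. This proves the claim.

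It follows that $\mu(\beta)=\res_1\tr(w_1\beta)$ for a unique short $w_1\in\bW_1$. By (\ref{mu}) it is horizontal, so $w_1=\varphi(w)$ with $w\in Z_0$. Set $b_0'=b_0-pw$, $b_1'=b_1-\varphi(w)$ and $b'_a=b_a$. Then (\ref{mu}) says that $\Lambda_{b'}=0$.

Let $x\in\bW$ be the sum of the part of $b'_0$ of negative degree and the part of $b'_1$ of non-negative degree. It is short. The vanishing of $\Lambda_{b'}$ on the multiples of the $u^j\,du$ by constant matrices shows that $x|_0=b'_0$ and $x|_1=b'_1$. The residue theorem then gives $\Lambda_{b'}(\alpha)=\sum_a\tr((x(a)-b_a)\res_a\alpha)$, so $b_a=x(a)$. Finally $\nabla x=\xi_\lambda$, as this holds on both circles.

So the triple $(\lambda,b,\mu)$ is determined by $(\lambda,x,w)$, which depends linearly on it. This embeds $\mathcal{K}$ in $\mathcal{R}\oplus Z_0$, where $\mathcal{R}$ is the space of pairs $(\lambda,x)$ with $x\in\bW$ short and $\nabla x=\xi_\lambda$.

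\medskip
\noindent{\bf Step 4:} We count dimensions.

For $(\lambda,x)\in\mathcal{R}$, the cocycle $\sum\lambda_i(\xi_i,y_i)-\partial^0x$ is of the form $(0,y)$ with $y\in Z_1$. If $y=0$, then $\lambda=0$ because the $\kappa(\delta_i)$ are linearly independent, and so $x\in H^0\otimes\bL$. Hence $\dim\mathcal{R}\leq z+h^0$, and $\dim\ker\Lambda\leq2z+h^0-h^2$.

We combine this with (\ref{dimQ}), (\ref{upper}) and Proposition \ref{euler}:
$$
\ell+\sum_az_a-h^0+h^2\ \leq\ \dim\im\Lambda\ \leq\ d_Kn^2+h^0+h^2-\ell.
$$
As $S$ has $d_K$ elements, this gives $2\ell\leq2h^0+\sum_a(n^2-z_a)$. \qed

\section{Application to Galois deformation spaces}
\label{application}

\subsection{Points of the closure}

We now see $\X$ as an analytic space over $C$. It is a closed subspace of an open unit polydisk, and up to translations we can take as coordinates finitely many matrix entries of the universal lift. Let $\Sigma\subset\X(\bar\Q_p)$ be the set of all semi-stable lifts, and let $\overline\Sigma$ be its closure in the Berkovich space $\X$.

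For $x\in\X$, the coordinates generate a dense subfield of $\HH(x)$ over $C$. So the space $\Der_x$ of all continuous $C$-linear derivations of $\HH(x)$ has finite dimension. The following result is proved in Section \ref{construction}.

\begin{theo}
\label{limit}
Let $x\in\overline\Sigma$, and suppose that $L=\HH(x)$ has value group $p^\Q$. There exists a solvable glued connection of rank $n$ over $L$ whose space of symmetries, relative to $\Der_x$, has dimension at most $n^2$.
\end{theo}

With Theorem \ref{moduli}, this gives:

\begin{coro}
\label{derivations}
For such a point $x$ we have $\dim\Der_x\leq N$.
\end{coro}

\subsection{Results}

By an affinoid subspace of $\X$ we mean a Zariski closed subspace of a strictly affinoid domain of $\X$. Two lifts with values in $\GL_n(\OO_C)$ are congruent modulo $p^m$ if their matrices are.

\begin{theo}
\label{congruence}
Let $Z$ be a reduced and irreducible affinoid subspace of $\X$ with $\dim Z>N$. There exist $h\in\OO(Z)$ of supremum norm $1$, a real number $\theta<1$ and an integer $m$, such that no $z\in Z(C)$ with $|h(z)|\geq\theta$ is congruent modulo $p^m$ to an element of $\Sigma$.
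\end{theo}

\begin{proof}
Let $x$ be a point of the Shilov boundary of $Z$. By Noether normalization, $\HH(x)$ is a finite extension of the completion of $C(T_1,\dots,T_{\dim Z})$ for the Gauss norm. So its value group is $p^\Q$, and the $\partial/\partial T_i$ extend to linearly independent continuous derivations of $\HH(x)$. By Corollary \ref{derivations}, $x$ is not in $\overline\Sigma$.

The point $x$ is the only point of $Z$ above a certain generic point of the canonical reduction of $Z$ (\cite[Proposition 2.4.4]{Berk}). So for each $y\neq x$ in $Z$ there is a function $h_y$ of supremum norm $1$ with $|h_y(x)|=1$ and $|h_y(y)|<1$. As $\overline\Sigma\cap Z$ is compact, a finite product $h$ of such functions has norm $1$ and satisfies $|h|<\theta$ on $\overline\Sigma\cap Z$, for some $\theta<1$.

Suppose that for each $m$ there are $z_m\in Z(C)$ with $|h(z_m)|\geq\theta$, and $z'_m\in\Sigma$ congruent to $z_m$ modulo $p^m$. Let $y\in Z$ be an accumulation point of $(z_m)$, so that $|h(y)|\geq\theta$. For any polynomial $g$ in the coordinates, $g(z_m)-g(z'_m)$ tends to $0$. So $y$ is also an accumulation point of $(z_m')$, and $y\in\overline\Sigma$. This contradicts the choice of $\theta$.
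\end{proof}

\begin{coro}
\label{dimension}
Let $Z$ be a locally closed analytic subspace of $\X$ such that every element of $Z(C)$ is a limit of elements of $\Sigma$. Then $\dim Z\leq N$.
\end{coro}

\begin{proof}
Otherwise we apply Theorem \ref{congruence} to a reduced and irreducible affinoid subspace of $Z$ of dimension larger than $N$. By the maximum principle it has a $C$-point with $|h|=1$, and this point is not a limit of elements of $\Sigma$.
\end{proof}

\section{Examples and questions}
\label{examples}

\subsection{Dimension $2$ over $\Q_p$}
\label{exdim2}

Let $K=\Q_p$ and $n=2$, so that $N=5$. Suppose as in \cite{Roz} that $\bar\rho$ has only scalar endomorphisms. The unframed deformation space with a fixed determinant has dimension $3$. The framing adds three dimensions, and unramified twists add one more.

So Corollary \ref{dimension} says that the limits of crystalline representations, which include the curves studied in \cite{Roz}, fill no piece of analytic surface in this space. This applies to the surfaces on which the Sen weights are constant, where the weights give no obstruction.

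Other curves do appear in the limit. Let $p>2$, and let $\chi$ be the part of the cyclotomic character with values in $1+p\Z_p$. Let $s\in\Z_p\setminus\Z$, and let $\mu_1,\mu_2$ be unramified characters with distinct reductions. There is a unique non-split extension of $\mu_2$ by $\mu_1\chi^s$, and it varies analytically with $(\mu_1,\mu_2,s)$. It becomes crystalline when $s$ is replaced by a positive multiple of $p-1$, and such integers are dense in $\Z_p$. Letting $\mu_1$, $\mu_2$ and the framing vary, we get a family of limits of dimension $5$, none of which is Hodge--Tate.

\subsection{Two open questions}
\label{questions}

Is the transcendence degree over $\bar\F_p$ of the residue field of $\HH(x)$ at most $N$ for every $x\in\overline\Sigma$? This would extend the dimension theorem of \cite{EG} to all formal models of affinoid domains of $\X$. Corollary \ref{derivations} does not answer it: the completion of $C(T^{1/p^\infty})$ has a transcendental residue field, but no non-zero continuous derivation.

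Conversely, suppose that a representation comes from a solvable glued connection, in the way described in the next section. Is it a limit of crystalline representations? We do not know this for general $n$ and $K$.

\section{The glued connection attached to a limit point}
\label{construction}

We now prove Theorem \ref{limit}.

\subsection{Modules attached to the Kummer tower}

For a closed interval $I\subset(0,1)$, let $\OO_I$ be the ring of Laurent series over $K_0$ that converge for $|u|\in I$. Fix a compatible system $\pi^\flat$ of $p$-power roots of $\pi$, and send $u$ to $[\pi^\flat]\in A_{\inf}$. Let $\Bt_I$ be the completion of $A_{\inf}[1/p,1/u]$ for the Gauss norms with $|u|\in I$. These norms are multiplicative and $G_K$-invariant, and $\OO_I\to\Bt_I$ is an isometry. For an interval $[s,1)$ we take projective limits. The elements of $\Bt_{[s,1)}$ that are fixed by $\varphi$ are those of $\Q_p$. For $g\in G_K$ we set $q_g=g(u)/u$, so that $|q_g-1|<1$ for each of these norms.

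We need two results. The first is the overconvergence of $(\varphi,\tau)$-modules in families, which extends the case of a single representation (\cite{GP}).

\begin{theo}[Karnataki--Poyeton, \cite{KP}]
\label{KP}
Let $V$ be a free representation of $G_K$ of rank $n$ over a reduced affinoid $\Q_p$-algebra $R$, with a free stable lattice. For $s$ close to $1$ there is a locally free $R\hot\OO_{[s,1)}$-module $D$ of rank $n$, with an isomorphism $\varphi^*D\simeq D|_{[s^{1/p},1)}$, and a $\varphi$-equivariant isomorphism between the base changes of $D$ and of $V$ to $R\hot\Bt_{[s,1)}$. At each rigid point $z$ these data specialize to the overconvergent $(\varphi,\tau)$-module of $V_z$.
\end{theo}

The second is Kisin's construction. Its comparison with $(\varphi,\tau)$-modules can be found in \cite{Gao}. Let $P_\infty=\prod_{i\geq0}\varphi^i(P/P(0))$.

\begin{theo}[Kisin, \cite{Kis06}]
\label{Kisin}
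Let $V_z$ be semi-stable. There is a vector bundle $\M_z$ on the open unit disk, with a Frobenius and a connection, such that $\M_z[1/P_\infty,\log u]$ has a horizontal basis in $D_{\mathrm{st}}(V_z)$. The connection has at most simple poles at $0$ and at the zeros of $P_\infty$, and it is unipotent after inverting $uP_\infty$. The Frobenius is a horizontal isomorphism $\varphi^*\M_z\simeq\M_z$ outside the zeros of $P$. Near the boundary of the disk, the comparison isomorphism identifies $\M_z$ with the overconvergent $(\varphi,\tau)$-module of $V_z$.
\end{theo}

Suppose that $s>|\pi|$. Then the identification of $\M_z$ with $D_z$ holds on all of $[s,1)$. Indeed, its matrix $X$ satisfies an equation $\varphi(X)=\Phi_1X\Phi_2$ with $\Phi_1,\Phi_2$ invertible on $[s^{1/p},1)$, which extends the convergence of $X^{\pm1}$ step by step.

Being unipotent, $\M_z$ is solvable at every point $\eta_{a,\rho}$ of the disk. The group $G_K$ fixes $D_{\mathrm{st}}(V_z)$ and acts on functions by $u\mapsto q_gu$. So on a circle without zeros of $P_\infty$, Taylor's formula gives
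\begin{equation}
\label{taylor}
g(v)=\sum_{j\geq0}(q_g-1)^j\binom{\nabla_u}{j}v\qquad\text{for all }v\in D_z\text{ and }g\in G_K.
\end{equation}

\subsection{Passing to the limit}

Let $x$ be as in Theorem \ref{limit}. We apply Theorem \ref{KP} to the universal lift on a large reduced affinoid domain defined over a finite extension of $\Q_p$, and we extend scalars to $C$. Fix $m\geq1$ large, and let $I$ be the image of $[r_-,r_+^{1/p}]$ by $\rho\mapsto\rho^{1/p^m}$. The annulus $Y^{(m)}$ where $|u|\in I$ is a $\mu_{p^m}$-torsor over $Y$ by $\varphi^m$.

The fiber of $D|_{Y^{(m)}}$ at $x$ is free, as the ring of a closed annulus over a field is a principal ideal domain. By approximation and compactness, $D|_{Y^{(m)}}$ has a basis $v_1,\dots,v_n$ over some affinoid neighborhood $U$ of $x$. We measure sections of $D$ by their coordinates in this basis.

Let $\widehat R$ be the separated completion of $\OO(U)$ for the supremum seminorm on $\Sigma\cap U$. As $x$ is in the closure of $\Sigma\cap U$, evaluation at $x$ gives a bounded map $\widehat R\to L$.

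Let $X$ be a Banach space over $\Q_p$. Then $\widehat R\hot X$ is the space of functions $\Sigma\cap U\to C\hot X$ that are uniform limits of elements of $\OO(U)\hot X$. We call these functions \emph{regular}. They can be evaluated at $x$, and an identity between them can be checked on $\Sigma\cap U$. If $X'\subset X$ is closed, it has a closed complement. So a regular function with values in $C\hot X'$ belongs to $\widehat R\hot X'$.

\subsection{Proof of Theorem \ref{limit}}

\noindent{\bf Step 1:} The connection is regular.

We first work on one of the two boundary circles of $Y^{(m)}$. Choose $\tau\in G_K$ that fixes $\mu_{p^\infty}$ and has $q_\tau\neq1$, and let $\lambda=\log q_\tau$. We can make $|\lambda|$ as small as we wish by replacing $\tau$ by a power. Let $v$ be one of the $v_i$. For $z\in\Sigma\cap U$ and $l\in\Z$, formula (\ref{taylor}) reads
\begin{equation}
\label{exptau}
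\tau^l(v)=\sum_{j\geq0}l^j\frac{\lambda^j\nabla_u^jv}{j!}.
\end{equation}
The left-hand side is bounded independently of $z$ and $l$, because $V$ has a stable lattice and $G_K$ acts isometrically on $\Bt_I$.

Let $\beta_z=\max_{j<n}\|\lambda^j\nabla_u^jv\|$. By Lemma \ref{DR}, if $|\lambda|\leq|p|$ the terms of (\ref{exptau}) with $j\geq n$ have norm at most $c_1|\lambda|\beta_z$, where $c_1$ depends only on $n$ and $p$. We take $l=0,\dots,n-1$ and invert a Vandermonde matrix. This gives $\beta_z\leq\max(c_2,c_3|\lambda|\beta_z)$, where $c_2$ does not depend on $z$, and $c_3$ depends only on $n$ and $p$.

We choose $\tau$ so that $c_3|\lambda|<1$. Then $\beta_z\leq c_2$, and by Lemma \ref{DR} the $\nabla_u^jv$ are bounded independently of $j$ and $z$. So by (\ref{exptau}), $p^{-k}(\tau^{p^k}-1)v$ tends to $\lambda\nabla_uv$ uniformly in $z$. Hence the matrix $A$ of $\nabla_u$ is regular on this circle.

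For each $z$, the matrix $\varphi^m(P)A$ is holomorphic on $Y^{(m)}$. The ring $\OO_I$ is closed in the product of the rings of the two boundary circles. So $\varphi^m(P)A$ is regular on $Y^{(m)}$, and we have a connection on $D|_{Y^{(m)}}$ over $\widehat R$. By Lemma \ref{DR}, the series (\ref{taylor}) for $v=v_i$ converges uniformly in $z$. So (\ref{taylor}) holds over $\widehat R$ and over $L$, on every circle of $Y^{(m)}$ without poles. It then holds for all sections $v$, as both sides are semi-linear in the same way.

\medskip
\noindent{\bf Step 2:} We descend to $Y$.

For $z\in\Sigma\cap U$, the module $D_z|_{Y^{(m)}}$ is the pullback of $\M_z|_Y$ by $\varphi^m$. So it carries a horizontal semi-linear action of $\mu_{p^m}$. On the two boundary circles, $\zeta$ acts by $\sum_j(\zeta-1)^j\binom{\nabla_u}{j}$. Indeed this operator is semi-linear over $u\mapsto\zeta u$, and on the image of $\varphi^m$ it is given by the same series for $\zeta^{p^m}=1$.

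By Lemma \ref{DR} these series converge uniformly in $z$. So the matrix of $\zeta$ is regular on both circles, and hence on $Y^{(m)}$ as in Step 1. Taking invariants, we get a finite projective module $\M$ on $Y$ over $\widehat R$, whose fiber at $z$ is $\M_z|_Y$. It has a connection with at most simple poles along $S$. The Frobenius of $D$ is horizontal and sends invariants to invariants, as this holds at every $z$. So it induces a horizontal isomorphism $\varphi^*(\M|_{Y_0})\simeq\M|_{Y_1}$.

Let $M$ be the base change of $\M$ to $L$. It is free, so it is a glued connection. Let $\eta_{a,\rho}\in\T$ and $t=u-a$, and let $v\in\M$. We measure sections by writing $\M$ as a direct summand of a free module. By Lemma \ref{DR}, the norm of $\binom{\nabla_t}{j}v$ at $\eta_{a,\rho}$ is $O(j^{n-1})$, uniformly in $z\in\Sigma\cap U$. The same bound then holds at $x$, so $M$ is solvable.

\medskip
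\noindent{\bf Step 3:} We bound the symmetries.

Let $\tilde\delta$ be a symmetry of $M$ above $\delta\in\Der_x$, and let $s=r^{1/p^m}$. Its pullbacks by $\varphi^m,\varphi^{m+1},\dots$ act on $D_x$ over consecutive annuli, and they agree on the common circles. So they define a lift of $\delta$ to $D_x$ over $[s,1)$ that commutes with $\varphi$.

We extend this lift $\Bt_{[s,1)}$-linearly to the base change of $V_x$ to $L\hot\Bt_{[s,1)}$. In the standard basis of $V_x$ it has the form $\delta+B$, where $B$ is a matrix fixed by $\varphi$. Expanding $B$ in a Banach basis of $L$ over $\Q_p$, we see that $B\in M_n(L)$. The map $\tilde\delta\mapsto B$ is $L$-linear.

As $\tilde\delta$ commutes with $\nabla$, formula (\ref{taylor}) on the circle $|u|=s$ shows that $\delta+B$ commutes with $G_K$. If $\rho_x:G_K\to\GL_n(L)$ is the lift at $x$, this means that
$$
\delta\rho_x(g)=\rho_x(g)B-B\rho_x(g)\qquad\text{for all }g\in G_K.
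$$
Suppose that $B=0$. Then $\delta$ kills the entries of $\rho_x$, which generate a dense subfield of $L$ over $C$. So $\delta=0$, and $\tilde\delta=0$. Hence $\sym$ embeds in $M_n(L)$, and $\dim\sym\leq n^2$. \qed

\end{document}
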